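# A Schwarz lemma and the density of arithmetic representations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Esnault and Kerz conjectured that arithmetic representations are dense in every Frobenius-stable closed subset of a deformation space of ℓ-adic local systems. They proved this for tame rank two systems on $\mathbb P^1\smallsetminus\{0,1,\infty\}$, using a structure theorem for invariant subsets of formal tori. We replace that structure theorem by a one-page density criterion, proved by a dimension count. The criterion also gives their second main theorem. With the same two arithmetic inputs that they use for it, we obtain the whole conjecture for $\ell>2$.

## 1. Introduction

### Setting

Let $X_0$ be a smooth geometrically connected variety over $\mathbb F_q$, of characteristic $p$. Put $X=X_0\otimes\overline{\mathbb F}_q$ and $G=\pi_1(X,x)$. Let $\ell\ne p$ be a prime. Let $\mathcal O\subset\overline{\mathbb Z}_\ell$ be the ring of integers of a finite extension of $\mathbb Q_\ell$, with residue field $\mathbb F$. Fix a continuous semisimple representation $\bar\rho:G\to \mathrm{GL}_r(\mathbb F)$.

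Let $\mathcal S$ be the set of isomorphism classes of continuous semisimple representations $\rho:G\to\mathrm{GL}_r(\overline{\mathbb Q}_\ell)$ with semisimplified reduction $\bar\rho$. Its Zariski topology is defined as follows. Take as coordinates the coefficients of the characteristic polynomials of $\rho(g)$, for $g$ in a sufficiently large finite subset of $G$. Centre them by subtracting lifts to $\mathcal O$ of their residual values. The closed sets are the common zero sets of power series in these coordinates belonging to $\mathcal O[[x_1,\dots,x_m]]\otimes_{\mathcal O}\overline{\mathbb Q}_\ell$.

A lift $\Phi\in\pi_1(X_0,x)$ of arithmetic Frobenius acts on representations by $(\Phi\rho)(g)=\rho(\Phi g\Phi^{-1})$. We may enlarge $\mathbb F_q$ and $\mathcal O$ freely, so we assume that $\Phi$ fixes $\bar\rho$. It then acts on $\mathcal S$. Its periodic points are called *arithmetic*.

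**Strong Conjecture** [EK22]. *If $Z\subset\mathcal S$ is closed and $\Phi^n(Z)=Z$ for some $n\geq1$, then the arithmetic points of $Z$ are dense in $Z$.*

The *Weak Conjecture* is the case $Z=\mathcal S$.

### Previous results

Esnault and Kerz proved the Strong Conjecture for $r=1$ when $X$ is proper or a torus [EK21]. The main theorems of [EK22] are the following.

**Theorem A.** *The Weak Conjecture holds if $X$ is a curve, $\bar\rho$ is absolutely irreducible and $\ell>2$.*

**Theorem B.** *The Strong Conjecture holds if $X=\mathbb P^1\smallsetminus\{0,1,\infty\}$, $r=2$ and $\bar\rho$ is tame. In this case the arithmetic points are exactly those with quasi-unipotent monodromy at $0,1,\infty$.*

Their proof of Theorem B uses pseudodeformation rings to pass to a formal torus. It then invokes the main theorem of [EK21], by which invariant closed subsets of that torus are finite unions of torsion translates of subtori. That theorem rests on an analysis of invariant ideals in Tate algebras and on de Jong's formal linearity theorem [dJ00]. Li [Li26] has recently extended this classification to mixed weights.

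Their proof of Theorem A is separate. It uses the smoothness of Mazur's deformation ring, de Jong's conjecture and Lafforgue's purity theorem. I know of no other proofs of Theorems A and B.

### What is new

Section 2 proves a criterion for the density of periodic points that allows arbitrary singularities. It can therefore be applied directly to the closed set $Z$, with no need to determine the shape of $Z$.

Section 3 deduces Theorem B for every $\ell\neq p$. It uses only standard algebra and Grothendieck's description of the tame fundamental group. Pseudorepresentations, Tate algebras and formal linearity are not needed.

Section 4 deduces Theorem A in the following stronger form, which appears to be new.

**Theorem C.** *If $\ell>2$, the Strong Conjecture holds for every $X$, $r$ and $\bar\rho$.*

Like the original proof of Theorem A, Section 4 relies on de Jong's conjecture, in the cases due to Gaitsgory, and on the theory of weights of Deligne and Lafforgue. We use no result of [EK21] or [EK22].

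Several ideas are borrowed. Using finite, generically reduced fixed schemes of powers of $\Phi$ close to the identity comes from the proof of Theorem A in [EK22], which builds on [dJ01] and [Dr01]. Using the eigenvalues of the three local monodromies comes from the proof of Theorem B there. The weight argument in Section 4 is in the spirit of Litt [Lit21].

## 2. The density criterion

Let $R$ be a quotient of $\mathcal O[[x_1,\dots,x_m]]$, with maximal ideal $\mathfrak m$. Let $S(R)$ be the set of continuous $\mathcal O$-algebra maps $z:R\to\overline{\mathbb Z}_\ell$, and write $f(z)$ for $z(f)$. This set is the maximal spectrum of the Noetherian ring $R\otimes_{\mathcal O}\overline{\mathbb Q}_\ell$ [GL96, A.2.2.2–3]. We give it the Zariski topology.

**Lemma 1 (Schwarz lemma).** *Suppose that $R$ is a domain and $d<\dim R$. Let $h,a_1,\dots,a_d\in R$ satisfy $\mathfrak m^e h\subset(a_1,\dots,a_d)$ for some $e\ge1$. Then*
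$$|h(z)|\le\max_i|a_i(z)|\qquad\text{for all }z\in S(R).$$

For $d=0$ the maximum is read as $0$. The bound does not depend on $e$, and this is what we shall use. The lemma also follows from McAdam's theorem on analytic spread [Mc80], but it has a short direct proof.

*Proof.* Suppose the inequality fails at $z$. Then $|a_i(z)/h(z)|<1$, so $z$ extends to a point $z'$ of $R'=R[[s_1,\dots,s_d]]$ with $s_i\mapsto a_i(z)/h(z)$. Choose a prime $\mathfrak q\subset\ker z'$ minimal over the $d$ elements $a_i-s_ih$, and put $B=R'/\mathfrak q$.

By Krull's height theorem, $\mathfrak q$ has height at most $d$. The complete local domain $R'$ is catenary, so
$$\dim B\ge\dim R'-d=\dim R>d.$$

In the domain $B$ we have $h\neq0$ and $\mathfrak m^e hB\subset (s_1,\dots,s_d)hB$. Cancelling $h$ gives $\mathfrak m^eB\subset(s_1,\dots,s_d)B$. Thus $B/(s_1,\dots,s_d)$ is Artinian, and $\dim B\le d$. This is a contradiction. ∎

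For an $\mathcal O$-algebra automorphism $\sigma$ of $R$, let $I_\sigma$ be the ideal generated by all $\sigma y-y$ with $y\in R$. Then $S(R/I_\sigma)$ is the set of fixed points of $\sigma$.

**Proposition 2.** *Let $\Phi$ be an $\mathcal O$-algebra automorphism of $R$, and put $R_n=R/I_{\Phi^n}$. Assume:*

$(*)$ *for every $n\ge1$, the ring $R_n$ is finite over $\mathcal O$ and $R_n[1/\ell]$ is reduced.*

*If a closed set $Z\subset S(R)$ is mapped into itself by a positive power of $\Phi$, then the periodic points of $Z$ are dense in $Z$.*

The idea is that, on a $d$-dimensional $Z$, the fixed points of $\sigma=\Phi^n$ are cut out by $d$ equations, up to a multiplier $c_\sigma$. As $\sigma$ approaches the identity, the equations tend to zero and the multiplier does not. Lemma 1 then forces a function vanishing at all periodic points to be zero.

*Proof.* **Step 1: reduction.** Under $(*)$, each $R_n[1/\ell]$ is a finite product of finite extensions of $\mathbb Q_\ell$. So $(*)$ persists when we enlarge $\mathcal O$, replace $\Phi$ by a power, or divide $R$ by a $\Phi$-stable ideal.

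Since $S(R)$ is Noetherian, a power of $\Phi$ that maps $Z$ into itself maps it onto itself and permutes its irreducible components. We may therefore assume that $Z$ is irreducible and $\Phi(Z)=Z$.

Let $f\in R\otimes\overline{\mathbb Q}_\ell$ vanish at the periodic points of $Z$. We must show that it vanishes on $Z$. After enlarging $\mathcal O$ and scaling $f$, we may assume that $f\in R$ and that $Z$ is cut out by elements of $R$. Divide $R$ by the ideal of all elements vanishing on $Z$. Now $R$ is a domain of characteristic zero, $Z=S(R)$, and each nonzero element of $R$ is nonzero at some point.

The function $f$ vanishes on $S(R_n)$, so it is zero in $R_n[1/\ell]$. Its image in $R_n$ therefore lies in the ideal of $\ell$-power torsion, which is a finite set. Hence for every $n$ there is an $e\geq1$ such that
$$\mathfrak m^e f\subset I_{\Phi^n}.\tag{1}$$

**Step 2: $d$ equations suffice.** Write $\dim R=d+1$, and choose a system of parameters $\ell,t_1,\dots,t_d$. Then $R$ is finite over its subring $\Lambda=\mathcal O[[t_1,\dots,t_d]]$. Write $R=\Lambda[y_1,\dots,y_k]$.

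Let $P_j\in\Lambda[Y]$ be a nonzero polynomial of least degree with $P_j(y_j)=0$. Factor it as $P_j=(Y-y_j)Q_j$ in $R[Y]$. Since the characteristic is zero, $Q_j(y_j)=P_j'(y_j)\ne0$. For a power $\sigma$ of $\Phi$, set
$$J_\sigma=(\sigma t_1-t_1,\dots,\sigma t_d-t_d),\qquad c_\sigma=\prod_jQ_j(\sigma y_j).$$
In particular $c_{\mathrm{id}}\neq0$.

Ideals of $R$ are closed, so $\sigma\lambda\equiv\lambda \pmod{J_\sigma}$ for every $\lambda\in\Lambda$. It follows that
$$(\sigma y_j-y_j)\,Q_j(\sigma y_j)=P_j(\sigma y_j)\equiv\sigma\big(P_j(y_j)\big)=0\pmod{J_\sigma}.$$
The ideal $I_\sigma$ is generated by $J_\sigma$ and the elements $\sigma y_j-y_j$. Therefore
$$c_\sigma I_\sigma\subset J_\sigma.\tag{2}$$

**Step 3: passage to the limit.** By (1), (2) and Lemma 1, for all $\sigma=\Phi^n$ with $n\ge1$ and all $z\in Z$,
$$|(c_\sigma f)(z)|\le\max_i|(\sigma t_i-t_i)(z)|.\tag{3}$$
For each $\nu$ the ring $R/\mathfrak m^\nu$ is finite, so some positive power $\sigma_\nu$ of $\Phi$ acts trivially on it. As $\nu\to\infty$, we have $\sigma_\nu t_i-t_i\to0$ and $c_{\sigma_\nu}\to c_{\mathrm{id}}$ in $R$.

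Thus (3) gives $(c_{\mathrm{id}}f)(z)=0$ for every $z$. Hence $c_{\mathrm{id}}f=0$, and so $f=0$. ∎

## 3. Proof of Theorem B

Let $G^t$ be the tame quotient of $G$. It is topologically generated by elements $g_0,g_1,g_\infty$ with $g_0g_1g_\infty=1$, where $g_a$ topologically generates an inertia group at $a$ [SGA1, XIII, 2.12]. Tame inertia has order prime to $p$, and Frobenius acts on it by the $q$-th power. Taking $X_0=\mathbb P^1_{\mathbb F_q}\smallsetminus\{0,1,\infty\}$, whose punctures are rational, we get
$$\Phi g_a\Phi^{-1}\ \text{ is conjugate in $G^t$ to }\ g_a^{\,q}.\tag{4}$$

Every $\rho\in\mathcal S$ factors through $G^t$. Indeed, $\rho(\ker\bar\rho)$ is a pro-$\ell$ group, whereas the wild inertia groups are pro-$p$ and lie in $\ker\bar\rho$.

Let $F$ be the free profinite group on $\gamma_0,\gamma_1$, and put $\gamma_\infty=(\gamma_0\gamma_1)^{-1}$. Write $G^t=F/N$, with $\gamma_a\mapsto g_a$. We recall the classical rigidity of rank two representations.

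**Lemma 3.** *A continuous semisimple two-dimensional representation of $F$, over $\overline{\mathbb Q}_\ell$ or $\overline{\mathbb F}_\ell$, is determined by the eigenvalues of $\gamma_0,\gamma_1,\gamma_\infty$.*

*Proof.* Let $L,M$ be the images of $\gamma_0,\gamma_1$. Use the Cayley–Hamilton identities for $L$ and $M$, together with
$$LM+ML=\operatorname{tr}(L)M+\operatorname{tr}(M)L+\operatorname{tr}(LM)-\operatorname{tr}(L)\operatorname{tr}(M).$$
They express each positive word in $L,M$ as a linear combination of $1,L,M,LM$, with coefficients determined by the given eigenvalues. So the trace and determinant of each positive word are determined. Positive words are dense in $F$, and the Brauer–Nesbitt theorem finishes the proof. ∎

**The space of eigenvalues.** Let $\bar\alpha_a,\bar\beta_a$ be the eigenvalues of $\bar\rho(g_a)$. They have order prime to $p$. Enlarging $\mathcal O$ and $\mathbb F_q$, we may assume that they lie in $\mathbb F$ and equal their own $q$-th powers.

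Let $T$ be the set of tuples $(\alpha_a,\beta_a)_{a=0,1,\infty}$ in $\overline{\mathbb Z}_\ell$ that lift these six eigenvalues and have product $1$. Write the first five entries as Teichmüller lifts times $1+u_1,\dots,1+u_5$. This identifies $T$ with $S(R)$ for $R=\mathcal O[[u_1,\dots,u_5]]$, and makes all six entries units of $R$.

The map $z\mapsto z^q$ on $T$ comes from the automorphism $1+u_i\mapsto(1+u_i)^q$ of $R$. For this automorphism,
$$R_n=R\big/\big((1+u_i)^{q^n-1}-1\big)_{1\le i\le 5}=\mathcal O\big[(\mathbb Z_\ell/(q^n-1))^5\big].$$
This is the group ring of a finite abelian group, so $(*)$ holds.

**A family of representations.** Define a continuous homomorphism $\varrho$ from $F$ to the profinite group $\mathrm{GL}_2(R)$ by
$$\varrho(\gamma_0)=\begin{pmatrix}\alpha_0&1\\0&\beta_0\end{pmatrix},\qquad
\varrho(\gamma_1)=\begin{pmatrix}\alpha_1&0\\w&\beta_1\end{pmatrix},\qquad
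w=\alpha_\infty^{-1}+\beta_\infty^{-1}-\alpha_0\alpha_1-\beta_0\beta_1.$$
The product of these matrices has trace $\alpha_\infty^{-1}+\beta_\infty^{-1}$ and determinant $(\alpha_\infty\beta_\infty)^{-1}$. So $\varrho(\gamma_a)$ has eigenvalues $\alpha_a,\beta_a$ for all three $a$.

For $z\in T$, let $\rho_z$ be the semisimplification of $z\circ\varrho$. By Lemma 3, it is the unique semisimple representation of $F$ with eigenvalues $z$, and its semisimplified reduction is $\bar\rho$.

By Clifford's theorem $\rho_z|_N$ is semisimple, so it is trivial exactly when its trace is identically $2$. Hence $\rho_z$ factors through $G^t$ exactly when $z$ lies in the closed set
$$W=\{z\in T:\ (\operatorname{tr}\varrho(\gamma))(z)=2\ \text{ for all }\gamma\in N\}.$$
The map $\pi:W\to\mathcal S$, $z\mapsto\rho_z$, has three properties.

1. It is surjective. Each $\rho\in\mathcal S$ is tame, and its eigenvalues, suitably ordered, form a point $z\in T$ with $\rho_z\cong\rho$.
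2. It is continuous. The coefficients of the characteristic polynomial of each $\varrho(\gamma)$ lie in $R$.
3. If $z\in W$, then $z^q\in W$ and $\pi(z^q)=\Phi\pi(z)$. Indeed, by (4) the tame representation $\Phi\rho_z$ has eigenvalues $z^q$.

**Density.** Let $Z\subset\mathcal S$ be closed, with $\Phi^n(Z)=Z$. Then $\pi^{-1}(Z)$ is closed in $T$ and is mapped into itself by $z\mapsto z^{q^n}$. By Proposition 2, its periodic points are dense in it. Their images are arithmetic by property 3, and dense in $Z$ by properties 1 and 2.

**The arithmetic points.** If $\Phi^n\rho\cong\rho$, then by (4) the $q^n$-th power map permutes the eigenvalues of each $\rho(g_a)$. They are therefore roots of unity.

Conversely, suppose that $\rho=\pi(z)$ and that the entries of $z$ are roots of unity. Then each $1+u_i(z)$ has $\ell$-power order. So $z$ is periodic under $z\mapsto z^q$, and $\rho$ is arithmetic. This proves Theorem B. ∎

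## 4. Proof of Theorems A and C

Now $X$ and $\bar\rho$ are arbitrary and $\ell>2$. After enlarging $\mathbb F_q$, assume that $x$ is rational and that $\Phi$ is the Frobenius element at $x$. Put
$$\Pi_n=\pi_1(X_0\otimes\mathbb F_{q^n},x)=G\rtimes\overline{\langle\Phi^n\rangle}.$$

### The cited results

**(dJ) De Jong's conjecture.** *Let $\mathbb F'$ be a finite field of characteristic $\ell>2$. In every continuous finite-dimensional representation of $\Pi_n$ over $\mathbb F'((t))$, the image of $G$ is finite.*

This is [dJ01, Conjecture 2.3]. De Jong reduces it to projective curves [dJ01, 2.4 and 2.17]. For that case we rely, as [EK22] does, on Gaitsgory [Ga07], whose introduction lists the sheaf-theoretic foundations he assumes. This is our only use of $\ell>2$.

**(W) Weights.** *Fix $\iota:\overline{\mathbb Q}_\ell\cong\mathbb C$. Let $V$ be a continuous finite-dimensional $\overline{\mathbb Q}_\ell$-representation of $\Pi_n$. Let $V_{\le0}$ and $V_{<0}$ be the sums of the generalized eigenspaces of $\Phi^{-n}$ whose eigenvalues satisfy $|\iota\lambda|\le1$ and $|\iota\lambda|<1$, respectively. Both are subrepresentations, and $G$ acts semisimply on $V_{\le0}/V_{<0}$.*

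Indeed, the corresponding lisse sheaf is $\iota$-mixed by Lafforgue [La02, VII.6–7]; see [De12, 1.6] for higher dimension. The assertions are then [De80, 3.4.1].

**(P) The pseudodeformation ring.** An $r$-dimensional *determinant* on an algebra is a unital multiplicative polynomial law $D$ to the base ring, homogeneous of degree $r$. Its trace $\operatorname{tr}(b)$ is the coefficient of $Y$ in $D(1+Yb)$. The trace is linear, and Newton's identities hold [Ch14, §1].

The group $G$ satisfies Mazur's finiteness condition, since $H^1(X',\mathbb F_\ell)$ is finite for each finite étale cover $X'$ of $X$. This gives the following facts.

- There is a universal continuous determinant $D:R[G]\to R$ lifting that of $\bar\rho$. The ring $R$ is a quotient of a power series ring in finitely many variables over $\mathcal O$. It is topologically generated by the coefficients of the polynomials $D(Y-g)$, $g\in G$ [Ch14, §3.1].
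- The determinant $D$ factors through the canonical Cayley–Hamilton quotient $E$ of $R[[G]]$. This algebra is a finite $R$-module, and $G\to E^\times$ is continuous for the $\mathfrak m$-adic topology [WE18, Proposition 3.6].
- Over an algebraically closed field, a determinant on an algebra comes from a unique semisimple representation [Ch14, Theorem A]. Applied to the specializations of $E$, this identifies $S(R)$ with $\mathcal S$. The topologies agree by the first fact.

### Verification of $(*)$

By functoriality, $\Phi$ acts compatibly on $R$, $E$ and $D$. By Proposition 2, it suffices to check $(*)$ for this action on $R$.

The group $G$ acts on $E_n=E\otimes_RR_n$ by left multiplication, and $\Phi^n$ acts on it $R_n$-linearly. Since the group of $R_n$-linear automorphisms of $E_n$ is profinite, these actions extend to a continuous action of $\Pi_n$. We apply (dJ) and (W) to this module.

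**The ring $R_n$ is finite over $\mathcal O$.** Otherwise $R_n/\ell R_n$ has a quotient $A$ that is a one-dimensional domain. The normalization of $A$ is $\mathbb F'[[t]]$ for a finite field $\mathbb F'$. Put $K=\mathbb F'((t))$.

By (dJ), there is an $m\ge1$ such that $g^m=1$ in $E_n\otimes_{R_n}K$ for all $g\in G$. Hence, in $K[Y]$,
$$D(Y-g)\ \text{ divides }\ D(Y^m-g^m)=(Y^m-1)^r.$$
So the coefficients of the monic polynomial $D(Y-g)$ are algebraic over $\mathbb F'$, and therefore lie in $\mathbb F'$. They topologically generate $A$. Thus $A\subset\mathbb F'$, a contradiction.

**The ring $C=R_n\otimes_{\mathcal O}\overline{\mathbb Q}_\ell$ is reduced.** Let $B$ be the $\overline{\mathbb Q}_\ell$-span of $G$ in $E_n\otimes_{\mathcal O}\overline{\mathbb Q}_\ell$. It is a finite-dimensional algebra and a representation of $\Pi_n$. The map $\operatorname{tr}:B\to C$ is $\Phi^n$-invariant. Its image generates $C$ as an algebra, by (P), the finiteness of $R_n$ and Newton's identities.

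We first show that the trace kills the Jacobson radical of $B$. The vector $1$ is fixed by $\Phi^n$ and generates $B$ under $G$. So (W) gives $B=B_{\le0}$, and shows that $B/B_{<0}$ is a semisimple $B$-module. It follows that $\operatorname{rad}B\subset B_{<0}$. The operator $\Phi^n-1$ is invertible on $B_{<0}$, so the invariant map $\operatorname{tr}$ vanishes there.

Next, $B$ is spanned by its radical and its idempotents. This is because $B/\operatorname{rad}B$ is a product of matrix algebras, matrix algebras are spanned by idempotents, and idempotents lift modulo the radical.

Finally, let $\varepsilon\in B$ be idempotent, and write $P(Y)=D(1-\varepsilon+Y\varepsilon)=\sum_i c_iY^i$. Multiplicativity gives $P(Y)P(Y')=P(YY')$, so each $c_i\in C$ is idempotent. Moreover $\operatorname{tr}(\varepsilon)=P'(1)=\sum_i i\,c_i$.

Thus $C$ is generated by idempotents. It is therefore a product of copies of $\overline{\mathbb Q}_\ell$, and its subring $R_n[1/\ell]$ is reduced.

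This proves $(*)$. Theorem C follows from Proposition 2, and Theorem A is a special case. ∎
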